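# The arithmetic of finite tensor categories: exponents, cyclotomic dimensions and Cauchy's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nondegenerate braided finite tensor category with diagonalizable double braiding is semisimple. This answers, in every characteristic, a 1998 question of Etingof and Gelaki. In particular, a finite-dimensional complex Hopf algebra is semisimple if and only if its exponent is finite. Over $\mathbb C$, without assuming semisimplicity, we also prove that Frobenius–Perron dimensions are cyclotomic integers, that Cauchy's theorem holds for the quasi-exponent, and that the quasi-exponent is bounded in terms of the rank of the center. All four results follow from one trace formula, proved with a coend.

## 1. Introduction

Bortolussi and Mombelli [BM] use ends and coends in place of sums over simple objects. They obtain the Peter–Weyl theorem, Morita duality and a formula for the relative Serre functor without semisimplicity. The theory of fusion categories also has an arithmetic part, which underlies most of its classification results and whose proofs rely on semisimplicity. We show that a coend argument carries several of its main theorems to all finite tensor categories.

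Let $k$ be algebraically closed. For a braided finite tensor category $\mathcal B$ with braiding $\beta$, put $\mu_{V,W}=\beta_{W,V}\beta_{V,W}$. Let $N(\mathcal B)$ be the least $N\geq1$ such that every $\mu_{V,W}^N$ is unipotent. It exists by Etingof's form of Vafa's theorem [E].

The *quasi-exponent* of a finite tensor category $\mathcal C$ is $\operatorname{qexp}(\mathcal C)=N(\mathcal Z(\mathcal C))$, where $\mathcal Z(\mathcal C)$ is the Drinfeld center. For a finite-dimensional Hopf algebra $H$, the *exponent* $\exp(H)$ is the order of the Drinfeld element $u\in D(H)$ [EG1, Theorem 2.5]. Over $\mathbb C$, $\operatorname{qexp}(H)$ is the least $N$ with $u^N$ unipotent. It equals $\operatorname{qexp}(\operatorname{Rep}H)$ [E, Proposition 6.1].

### Previous results

* **Exponents.** Semisimple and cosemisimple Hopf algebras have finite exponent [EG1, Theorem 4.3]. Etingof and Gelaki asked whether semisimplicity of $u$ forces $H$ and $H^*$ to be semisimple, both in characteristic zero and in positive characteristic [EG1, Question 5.3]. They proved this for group algebras, and for pointed Hopf algebras in characteristic zero. The latter result was extended to Hopf algebras whose coradical is a Hopf subalgebra [LZ, Li].
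* **Cyclotomicity.** Frobenius–Perron dimensions in complex *fusion* categories are cyclotomic integers [ENO].
* **Cauchy's theorem.** For a *semisimple* complex Hopf algebra, every prime dividing the dimension divides the exponent [KSZ]. This was extended to integral fusion categories [NS1] and to spherical fusion categories [BNRW].
* **Boundedness.** The order of the twist of a *semisimple* modular category is bounded in terms of its rank [BNRW].

### New results

To my knowledge, none of the following was known without semisimplicity or special structural assumptions. An endomorphism is *diagonalizable* if its minimal polynomial has no repeated root.

**Theorem A.** *Let $\mathcal B$ be a nondegenerate braided finite tensor category over $k$, of any characteristic. If every $\mu_{V,W}$ is diagonalizable, then $\mathcal B$ is semisimple. Consequently:*

1. *A nondegenerate ribbon finite tensor category is semisimple if and only if its twist is diagonalizable.*
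2. *If the Drinfeld element of $D(H)$ is semisimple, then $H$ and $H^*$ are semisimple. In characteristic zero, $H$ is semisimple if and only if $\exp(H)<\infty$.*

In the remaining statements $k=\mathbb C$ and $\zeta_N=e^{2\pi i/N}$.

**Theorem B.** *Let $\mathcal C$ be any finite tensor category and $N=\operatorname{qexp}(\mathcal C)$. Then $\operatorname{FPdim}(X)\in\mathbb Z[\zeta_N]$ for all $X\in\mathcal C$. If $\mathcal B$ is nondegenerate braided, every ring homomorphism from its Grothendieck ring to $\mathbb C$ takes values in $\mathbb Z[\zeta_{N(\mathcal B)}]$.*

**Theorem C.** *Every prime dividing the algebraic norm of $\operatorname{FPdim}(\mathcal C)$ divides $\operatorname{qexp}(\mathcal C)$. For nondegenerate braided $\mathcal B$, every prime dividing the norm of $\operatorname{FPdim}(\mathcal B)$ divides $N(\mathcal B)$. In particular, every prime dividing the dimension of a finite-dimensional Hopf algebra divides its quasi-exponent.*

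**Theorem D.** *For nondegenerate braided $\mathcal B$ with $r$ simple objects, $N(\mathcal B)$ is bounded by a function of $r$.*

Thus, for fixed $r$, all Frobenius–Perron dimensions lie in one cyclotomic field, and only finitely many primes can divide the norm of $\operatorname{FPdim}(\mathcal B)$. Here are two applications.

**Corollary E.** *If $H$ is a finite-dimensional pointed Hopf algebra, then $\dim H$ and $|G(H)|$ have the same prime divisors. Every prime dividing the dimension of a finite-dimensional Nichols algebra over a finite group $G$ divides $|G|$.*

*Proof.* We have $\operatorname{qexp}(H)=\exp G(H)$ [EG2, Theorem 4.6]. Apply Theorem C and the Nichols–Zoeller theorem. For a Nichols algebra, take its bosonization. ∎

**Corollary F.** *Let $V$ be an $\mathbb N$-graded, simple, self-contragredient, $C_2$-cofinite vertex operator algebra whose category of grading-restricted generalized modules is rigid. If this category is not semisimple, then $L_0$ has a nontrivial Jordan block on some module.*

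*Proof.* By McRae [M], the category is a nondegenerate ribbon finite tensor category with twist $e^{2\pi iL_0}$. Apply Theorem A(1). ∎

### Method

We study the trace of a braid that rotates the factors of $X^{\otimes n}$. When $n$ is a power of a prime $p$ in a suitable residue class, this trace is congruent modulo $p$ to a dimension. We also show that it is a polynomial in $n$ on residue classes. Comparing these facts at the constant term of the polynomial gives the arithmetic results.

The congruence for rotations of prime order comes from [KSZ]. The symmetry of the torus behind our trace formula appears, in the semisimple case, in [NS2, SZ]. Linear recursiveness and cyclotomic integrality of the indicators of a Hopf algebra were proved in [KMN, S1]. Our use of a trace that vanishes on projective objects goes back to Lorenz [Lo].

## 2. Conventions

We follow [EGNO] and suppress associativity constraints. Duals have maps $\mathrm{ev}_A:A^*\otimes A\to\mathbf1$ and $\mathrm{coev}_A:\mathbf1\to A\otimes A^*$.

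The reverse braiding is $\beta^-_{V,W}=\beta_{W,V}^{-1}$. *Nondegenerate* means that the canonical functor $(\mathcal B,\beta)\boxtimes(\mathcal B,\beta^-)\to\mathcal Z(\mathcal B)$ is an equivalence; see [S2] for equivalent conditions.

We use the following standard facts [EGNO, Chapters 4, 6–8].

* Projective objects are closed under duals and under tensoring with any object. If $\mathbf1$ is projective, the category is semisimple.
* Let $X_1,\dots,X_r$ be the simple objects and $P_i$ their projective covers. The regular element $R=\sum_i\operatorname{FPdim}(X_i)[P_i]$ satisfies $[V]R=\operatorname{FPdim}(V)R$. The Frobenius–Perron dimension of the category is $\operatorname{FPdim}(R)$.
* The center $\mathcal Z(\mathcal C)$ is finite and nondegenerate, of dimension $\operatorname{FPdim}(\mathcal C)^2$. The right adjoint $I$ of the forgetful functor satisfies
$$\operatorname{FPdim}I(X)=\operatorname{FPdim}(\mathcal C)\operatorname{FPdim}(X).\tag{1}$$

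From now on $\mathcal B$ is nondegenerate braided, with Grothendieck ring $\mathrm{Gr}$. In a tensor product, $s_i$ denotes the braiding of factors $i$ and $i+1$, and $s_i^{-1}$ denotes the opposite crossing. Compositions are read from right to left.

## 3. Partial traces

We do not assume a pivotal structure. Put $\gamma_A=\beta_{A,A^*}\mathrm{coev}_A:\mathbf1\to A^*\otimes A$. This family is dinatural. Each $\gamma_A$ is the coevaluation of a duality, with evaluation $\mathrm{ev}_A\beta^{-1}_{A^*,A}$. Hence
$$F\longmapsto F^\sharp=(\mathrm{id}_{A^*}\otimes F)(\gamma_A\otimes\mathrm{id}_V)\tag{2}$$
is a natural bijection $\operatorname{Hom}(A\otimes V,W)\to\operatorname{Hom}(V,A^*\otimes W)$.

For $F:A\otimes V\to A\otimes W$, define
$$\operatorname{tr}_A(F)=(\mathrm{ev}_A\otimes\mathrm{id}_W)F^\sharp:V\to W.$$
Define $\gamma^-$ and $\operatorname{tr}^-$ in the same way from $\beta^-$.

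**Lemma 1.** *Whenever the expressions are defined:*

* (T1) $\operatorname{tr}_A((\mathrm{id}\otimes g)F(\mathrm{id}\otimes g'))=g\operatorname{tr}_A(F)g'$, *and* $\operatorname{tr}_A(F\otimes\mathrm{id})=\operatorname{tr}_A(F)\otimes\mathrm{id}$.
* (T2) $\operatorname{tr}_A((a\otimes\mathrm{id})F)=\operatorname{tr}_{A'}(F(a\otimes\mathrm{id}))$ *for* $a:A'\to A$.
* (T3) $\operatorname{tr}_A(\beta_{A,A})=\mathrm{id}_A$.
* (T4) $\operatorname{tr}_{A'}\operatorname{tr}_A(F)=\operatorname{tr}_{A\otimes A'}(F(\mu_{A,A'}\otimes\mathrm{id}))$.

*The same holds for $\operatorname{tr}^-$, with $\beta^-$ and $\mu^{-1}$.*

*Proof.* (T1) is immediate, and (T2) is dinaturality of $\mathrm{ev}$ and $\gamma$. Naturality and the hexagon axiom give
$$(\mathrm{ev}_A\otimes\mathrm{id})(\mathrm{id}\otimes\beta_{A,A})=(\mathrm{id}\otimes\mathrm{ev}_A)(\beta_{A,A^*}^{-1}\otimes\mathrm{id}).$$
Composing with $\gamma_A\otimes\mathrm{id}$ reduces (T3) to a zigzag identity.

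For (T4), use (2) to write
$$(\mathrm{id}\otimes\gamma_A\otimes\mathrm{id})\gamma_{A'}=(\mathrm{id}\otimes g)\gamma_{A\otimes A'},\qquad g\in\operatorname{End}(A\otimes A').$$
Then (T4) holds with $g$ in place of $\mu_{A,A'}$. To find $g$, take $F=\beta_{A\otimes A',A\otimes A'}=s_2s_1s_3s_2$. The right side is $g$, by naturality, (T1) and (T3). On the left, $\operatorname{tr}_A$ removes $s_1$. After renumbering the factors, what remains is $s_1s_2s_1=s_2s_1s_2$. Then $\operatorname{tr}_{A'}$ removes the middle crossing and leaves $\mu_{A,A'}$. ∎

By (2) and dinaturality, there is a natural automorphism $z$ of the identity functor such that $\gamma_W=(\mathrm{id}\otimes z_W)\gamma_W^-$. Equivalently,
$$\operatorname{tr}_W(F)=\operatorname{tr}^-_W(F(z_W\otimes\mathrm{id})).\tag{3}$$

**Lemma 2.**

* (a) $\operatorname{tr}_W(\beta_{W,W}^{-1})=z_W$.
* (b) *Every polynomial annihilating $\mu_{W^*,W}$ annihilates $z_W$.*
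* (c) $\mu_{V,W}^2=z_{V\otimes W}^{-1}(z_V\otimes z_W)$.
* (d) *There is an integer $N$, invertible in $k$, such that every $\mu_{V,W}^N$ is unipotent.*

*Proof.* (a) follows from (3) and (T3).

(b) We have $\mu_{W^*,W}\gamma_W^-=\gamma_W=(\mathrm{id}\otimes z_W)\gamma_W^-$, and $\mu_{W^*,W}$ commutes with $\mathrm{id}\otimes z_W$. So $f(\mu_{W^*,W})\gamma_W^-=(\mathrm{id}\otimes f(z_W))\gamma_W^-$ for every polynomial $f$. Now use (2).

(c) Express $\operatorname{tr}_W\operatorname{tr}_V$ through $\operatorname{tr}^-_{V\otimes W}$ by applying (3) and (T4) in either order. Evaluating on $\beta^{-1}_{V\otimes W,V\otimes W}$ gives $\mu_{V,W}z_{V\otimes W}=(z_V\otimes z_W)\mu_{V,W}^{-1}$.

(d) We recall the proof of [E, Theorem 4.1], which works in any characteristic. Write $|V|=\operatorname{FPdim}V$. For an automorphism $f$ of $V$, put
$$\delta(f)=\sum_i|X_i|\otimes\det\big(f\mid\operatorname{Hom}(P_i,V)\big)\in\mathbb R\otimes_{\mathbb Z}k^\times.$$
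This is additive under composition and on exact sequences. Tensoring $f$ with $\mathrm{id}_W$ multiplies it by $|W|$. Put $b(V,W)=\delta(\mu_{V,W})$ and $a(V)=\delta(z_V)$, and extend linearly. The hexagon axiom gives
$$b(V\otimes V',W)=|V'|\,b(V,W)+|V|\,b(V',W).$$
Taking $V'=R$ gives $b=0$. By (c), $a(V\otimes W)=|W|a(V)+|V|a(W)$, and taking $W=R$ gives $a=0$. Hence $z$ is a root of unity on each simple object, and (c) finishes the proof. ∎

Let $M\in\mathcal Z(\mathcal B)$ have half-braiding $\sigma_A:M\otimes A\to A\otimes M$. Define
$$\xi_M=\operatorname{tr}_M(\sigma_M)\in\operatorname{End}_{\mathcal B}(M).$$
By (T2), naturality of $\sigma$ and (T1), every morphism $g:X\to M$ in $\mathcal B$ satisfies
$$\operatorname{tr}_X\big(\sigma_X(g\otimes\mathrm{id}_X)\big)=\xi_Mg.\tag{4}$$
It follows that $\xi$ commutes with morphisms of $\mathcal Z(\mathcal B)$.

**Lemma 3.** *On the image $V\otimes W$ of $V\boxtimes W$ in $\mathcal Z(\mathcal B)$,*
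$$\xi_{V\otimes W}=(\mathrm{id}_V\otimes z_W)\mu_{V,W}^{-1}.\tag{5}$$
*If all $\mu^N$ are unipotent, then all $\xi_M^N$ are unipotent. If all $\mu^N$ are identities, then all $\xi_M^N$ are identities.*

*Proof.* For $M=V\otimes W$ we have $\sigma_M=s_2s_1s_3^{-1}s_2^{-1}$. Applying $\operatorname{tr}_V$ and renumbering gives $s_1s_2^{-1}s_1^{-1}=s_2^{-1}s_1^{-1}s_2$. By Lemma 2(a), applying $\operatorname{tr}_W$ then gives
$$\beta_{V,W}^{-1}(z_W\otimes\mathrm{id})\beta_{V,W}=\mathrm{id}_V\otimes z_W.$$
By (T4) and (4), this iterated trace also equals $\xi_M\mu_{V,W}$. This proves (5).

The two factors in (5) commute, so Lemma 2(b) proves the remaining claims for these objects. By nondegeneracy, every object of $\mathcal Z(\mathcal B)$ is a quotient of one of them. ∎

## 4. The trace formula

Fix $X\in\mathcal B$. The coend
$$T=\int^{A\in\mathcal B}A^*\otimes X\otimes A$$
exists and underlies the free object of $\mathcal Z(\mathcal B)$ on $X$ [DS, BV, S3]. Let $i_A$ be its structure maps and put $\eta=i_{\mathbf1}:X\to T$. Its half-braiding satisfies
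$$(\mathrm{ev}_A\otimes\mathrm{id}_T)\big(\mathrm{id}_{A^*}\otimes\sigma_A(\eta\otimes\mathrm{id}_A)\big)=i_A.$$

A morphism $F:A\otimes X\to X\otimes A$ can be closed along $A$ or along $X$:
$$[F]=i_AF^\sharp=\operatorname{tr}_A\big(\sigma_A(\eta\otimes\mathrm{id}_A)F\big)\in\operatorname{Hom}(X,T),$$
$$\operatorname{cl}(F)=\operatorname{tr}^-_X(F\beta_{A,X}^{-1})\in\operatorname{End}(A).$$
The next lemma says that the first closure determines ordinary linear traces of the second.

**Lemma 4.** *Let $Z\in\mathcal B$, and suppose that $X$ or $Z$ is projective. There is a linear form $\tau$ on $\operatorname{Hom}(X,T)$ such that, for all $A$ and $F$,*
$$\operatorname{Tr}\big(\operatorname{cl}(F)\mid\operatorname{Hom}(Z,A)\big)=\tau([F]).$$

*Proof.* Put $\omega=(\mathrm{id}_{X^*}\otimes\beta_{Z,X}^{-1})(\gamma_X^-\otimes\mathrm{id}_Z):Z\to X^*\otimes Z\otimes X$. For $g:Z\to A$, naturality gives
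$$\operatorname{cl}(F)g=(\mathrm{ev}_X\otimes\mathrm{id}_A)\big(\mathrm{id}_{X^*}\otimes F(g\otimes\mathrm{id}_X)\big)\omega.$$
Choose a projective $Q$ and maps $\pi:Q\to X$ and $\tilde\omega:Z\to X^*\otimes Z\otimes Q$ with $(\mathrm{id}\otimes\pi)\tilde\omega=\omega$. If $X$ is projective, take $\pi=\mathrm{id}$. If $Z$ is projective, take $\pi$ to be an epimorphism and lift $\omega$.

For $G:A\otimes Q\to X\otimes A'$, define $L_G:\operatorname{Hom}(Z,A)\to\operatorname{Hom}(Z,A')$ by
$$L_G(g)=(\mathrm{ev}_X\otimes\mathrm{id}_{A'})\big(\mathrm{id}_{X^*}\otimes G(g\otimes\mathrm{id}_Q)\big)\tilde\omega.$$
For $a:A'\to A$, the operators $L_{(\mathrm{id}\otimes a)G}=a_*L_G$ and $L_{G(a\otimes\mathrm{id})}=L_Ga_*$ have the same trace. By (2), the assignment $G^\sharp\mapsto\operatorname{Tr}L_G$ is therefore a dinatural family of linear forms on the spaces $\operatorname{Hom}(Q,A^*\otimes X\otimes A)$.

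The functor $\operatorname{Hom}(Q,-)$ is an exact functor between finite abelian categories. It has a right adjoint and so preserves coends. Hence there is a linear form $\tau_0$ on $\operatorname{Hom}(Q,T)$ with $\operatorname{Tr}L_G=\tau_0(i_AG^\sharp)$.

For $G=F(\mathrm{id}\otimes\pi)$, the operator $L_G$ is composition with $\operatorname{cl}(F)$, and $G^\sharp=F^\sharp\pi$. So we can take $\tau(g)=\tau_0(g\pi)$. ∎

Put $A_n=X^{\otimes n}$ and $c_n=s_1\cdots s_{n-1}\in\operatorname{End}(A_n)$, with $c_1=\mathrm{id}$. The full twist $\Phi_n=c_n^n$ satisfies the standard braid identity
$$\Phi_{n+1}=(\Phi_n\otimes\mathrm{id}_X)\mu_{A_n,X},\tag{6}$$
in which the two factors commute. Let $E_n$ be composition with $c_n^{\,n-1}$ on $\operatorname{Hom}(Z,A_n)$, and set
$$t(n)=\operatorname{Tr}E_n,\qquad h(n)=\dim\operatorname{Hom}(Z,X^{\otimes n}).$$

**Proposition 5 (trace formula).** *If $X$ or $Z$ is projective, then $t(n)=\tau(\xi_T^{\,n}\eta)$ for all $n\geq1$.*

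*Proof.* Regard $F_n=\Phi_n\otimes\mathrm{id}_X\in\operatorname{End}(X^{\otimes(n+1)})$ as a morphism $A_n\otimes X\to X\otimes A_n$. We compute its two closures.

By naturality, $F_n\beta_{A_n,X}^{-1}=s_n^{-1}\cdots s_1^{-1}(\mathrm{id}_X\otimes\Phi_n)$. The trace $\operatorname{tr}^-_X$ removes $s_1^{-1}$. Thus $\operatorname{cl}(F_n)=c_n^{-1}\Phi_n=c_n^{\,n-1}$.

Next, put $G_n=\sigma_{A_n}(\eta\otimes\mathrm{id}_{A_n})$. Then $[F_n]=\operatorname{tr}_{A_n}(G_nF_n)$, and the half-braiding axiom gives $G_{n+1}=(\mathrm{id}_{A_n}\otimes\sigma_X)(G_n\otimes\mathrm{id}_X)$. By (4), $[F_1]=\xi_T\eta$. Using (4), then (T1), then (T4) and (6), we get
$$\begin{aligned}
\xi_T[F_n]&=\operatorname{tr}_X\big(\sigma_X([F_n]\otimes\mathrm{id}_X)\big)\\
&=\operatorname{tr}_X\operatorname{tr}_{A_n}\big(G_{n+1}(\Phi_n\otimes\mathrm{id}_{X\otimes X})\big)\\
&=\operatorname{tr}_{A_{n+1}}\big(G_{n+1}(\Phi_{n+1}\otimes\mathrm{id}_X)\big)=[F_{n+1}].
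\end{aligned}$$
Hence $[F_n]=\xi_T^{\,n}\eta$, and Lemma 4 applies. ∎

## 5. A Fermat congruence for tensor powers

Throughout, $q>1$ denotes a power of a prime $p$. Congruences modulo $p$ are taken after tensoring with the local ring $\mathbb Z_{(p)}$. "Almost all" means all but finitely many.

If an integer is a sum of $h$ complex $q$-th roots of unity, then it is congruent to $h$ modulo $p$. This holds because $(1-\zeta_q)\mathbb Z[\zeta_q]\cap\mathbb Z=p\mathbb Z$.

**Lemma 6.** *Fix a residue class coprime to its modulus, and a complex polynomial $f$. Suppose that for each positive $n$ in this class, $f(n)$ is a sum of $h(n)$ $n$-th roots of unity. Then $f$ has rational coefficients, and $h(q)\equiv f(0)\pmod p$ for almost all prime powers $q$ in the class.*

*Proof.* We may assume $f\ne0$. By Dirichlet's theorem, choose two disjoint sets of $\deg f+1$ primes in the class, with products $m$ and $m'$. Interpolation shows that the coefficients of $f$ lie in $\mathbb Q(\zeta_m)\cap\mathbb Q(\zeta_{m'})=\mathbb Q$.

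Thus $f(q)$ is an integer, and $f(q)\equiv h(q)\pmod p$. Let $b$ be a common denominator of the coefficients. Then $f(q)-f(0)\in(q/b)\mathbb Z$, which lies in $p\mathbb Z_{(p)}$ unless $q\mid b$. ∎

**Proposition 7.** *Suppose that $X$ or $Z$ is projective and that all $\mu^N$ are unipotent.*

* (a) *Suppose that all $\mu^N$ are identities and that $\operatorname{char}k\in\{0,p\}$. Then $h(q)\equiv h(1)\pmod p$ whenever $q\equiv1\pmod N$.*
* (b) *If $k=\mathbb C$, there is $\kappa(Z,X)\in\mathbb Q$ such that*
$$\dim\operatorname{Hom}(Z,X^{\otimes q})\equiv\kappa(Z,X)\pmod p$$
*for almost all prime powers $q\equiv1\pmod N$.*

*Proof.* By (6), $\Phi_n^N$ is unipotent. For $n\equiv1\pmod N$, the operator $E_n^n$ is composition with $\Phi_n^{n-1}$ and is therefore unipotent. So $t(n)$ is a sum of $h(n)$ $n$-th roots of unity.

(a) Lemma 3 and Proposition 5 give $t(q)=t(1)=h(1)$ in $k$. In characteristic zero, use the observation before Lemma 6. In characteristic $p$, every $q$-th root of unity is $1$, so $t(q)=h(q)$ in $k$.

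(b) By Lemma 3, $\xi_T^N-\mathrm{id}$ is nilpotent. By the binomial theorem, $\xi_T^{1+jN}$ is a polynomial in $j$. So $t(n)$ is a polynomial on the class $n\equiv1\pmod N$, and Lemma 6 applies. ∎

## 6. Proofs of Theorems A, B and C

Let $K$ be the Grothendieck group of projective objects of $\mathcal B$. It is a commutative ring, possibly without unit, and a $\mathrm{Gr}$-module. Define $\varepsilon:K\to\mathbb Z$ by $\varepsilon([P])=\dim\operatorname{Hom}(\mathbf1,P)$.

Put $Q_j={}^*P_j$. Since $\operatorname{Hom}(\mathbf1,Q_j\otimes V)\cong\operatorname{Hom}(P_j,V)$, we have
$$\varepsilon([Q_j][V])=[V:X_j].\tag{7}$$

### Proof of Theorem A

By Lemma 2(d) and diagonalizability, $\mu^N=\mathrm{id}$ for some $N$ invertible in $k$. Suppose that $\mathcal B$ is not semisimple.

Consider $d(V)=\mathrm{ev}_V\gamma_V\in k$. This is the quantum trace of the natural Drinfeld morphism $V\to V^{**}$, so it is additive on exact sequences [EGNO, §4.7]. Clearly $d(\mathbf1)=1$. If $P$ is projective, then $d(P)=0$, since otherwise $\mathbf1$ would be a summand of the projective object $P^*\otimes P$.

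Compose $d$ with a linear projection of $k$ onto its prime field that fixes $1$. This preserves these properties, so we may assume that $d$ takes values in the prime field. Choose integers $a_j$ and $b$, with $b\ne0$ in $k$, such that $a_j=b\,d(X_j)$ in $k$. Put $x=\sum_ja_j[Q_j]$.

By (7), $\varepsilon(x[V])=b\,d(V)$ in $k$. For $q>1$, the element $x^{q-1}$ is a combination of projective classes. Therefore
$$\varepsilon(x)=b,\qquad\varepsilon(x^q)=0\qquad\text{in }k.\tag{8}$$

In characteristic $p$, choose a power $q\equiv1\pmod N$ of $p$. In characteristic zero, choose a prime $q=p\equiv1\pmod N$ not dividing $b$. In both cases $x^q\equiv\sum_ja_j[Q_j]^q\pmod{pK}$. Proposition 7(a), with $Z=\mathbf1$ and $X=Q_j$, now gives $\varepsilon(x^q)\equiv\varepsilon(x)\pmod p$. This contradicts (8), so $\mathcal B$ is semisimple.

For (1), a twist $\theta$ satisfies $\mu_{V,W}=\theta_{V\otimes W}(\theta_V^{-1}\otimes\theta_W^{-1})$, with commuting factors. So if $\theta$ is diagonalizable, then so is $\mu$. The converse in (1) is clear.

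For (2), the eigenvalues of $u$ are roots of unity [EG1, Theorem 4.8]. If $u$ is semisimple, its order is therefore finite and invertible in $k$. The double braiding of $\operatorname{Rep}D(H)=\mathcal Z(\operatorname{Rep}H)$ has the same order [EG1, Theorem 2.5]. Hence $D(H)$ is semisimple, and so are its Hopf subalgebras $H$ and $H^{*\mathrm{cop}}$. In characteristic zero, an element of finite order is semisimple, and the converse implication is [EG1, Theorem 4.3]. ∎

### Proof of Theorem B

Let $N=N(\mathcal B)$ and $x=[X]\in\mathrm{Gr}$. Apply Proposition 7(b) with $Z=P_i$ for every $i$. The element $y=\sum_i\kappa(P_i,X)[X_i]\in\mathrm{Gr}\otimes\mathbb Q$ then satisfies $x^p\equiv y\pmod p$ for almost all primes $p\equiv1\pmod N$.

Let $\chi:\mathrm{Gr}\to\mathbb C$ be a ring homomorphism. Its values are algebraic integers in some Galois number field $L$ containing $\zeta_N$. Let $g\in\operatorname{Gal}(L/\mathbb Q(\zeta_N))$. By Chebotarev's theorem, $g$ is the Frobenius element over $\mathbb Q$ of infinitely many primes $\mathfrak p$ of $L$. The rational primes $p$ below them satisfy $p\equiv1\pmod N$. For almost all of them,
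$$g(\chi(x))\equiv\chi(x)^p\equiv\chi(y)\pmod{\mathfrak p}.$$
Hence $g(\chi(x))=\chi(y)$. This holds for every $g$, including the identity. So $\chi(x)$ is an algebraic integer in $\mathbb Q(\zeta_N)$.

For a general $\mathcal C$, take $\mathcal B=\mathcal Z(\mathcal C)$ and $\chi=\operatorname{FPdim}$. By (1), the algebraic integer $\operatorname{FPdim}X=\operatorname{FPdim}I(X)/\operatorname{FPdim}I(\mathbf1)$ lies in $\mathbb Q(\zeta_N)$. ∎

### Proof of Theorem C

Let $N=N(\mathcal B)$, $\mathcal O=\mathbb Z[\zeta_N]$ and $D=\operatorname{FPdim}\mathcal B$. By Theorem B, $d_j=\operatorname{FPdim}X_j\in\mathcal O$. Put $x=\sum_jd_j[Q_j]\in K\otimes\mathcal O$. Then $\operatorname{FPdim}x=D$, and (7) gives $\varepsilon(x[V])=\operatorname{FPdim}V$. Hence $\varepsilon(x^q)=D^{q-1}$.

If $q\equiv1\pmod N$, then $a^q\equiv a\pmod p$ for all $a\in\mathcal O$. So $x^q\equiv\sum_jd_j[Q_j]^q\pmod p$. Put $\kappa=\sum_jd_j\kappa(\mathbf1,Q_j)$. Proposition 7(b) gives
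$$D^{q-1}\equiv\kappa\pmod p\tag{9}$$
for almost all prime powers $q\equiv1\pmod N$.

First let $q=p\equiv1\pmod N$ be a prime not dividing the norm of $D$. Then $D^{p-1}\equiv1\pmod p$. Thus $\kappa\equiv1$ modulo infinitely many primes, and so $\kappa=1$.

Now let $p$ be any prime not dividing $N$. Infinitely many powers of $p$ are congruent to $1$ modulo $N$, so (9) holds for one of them. Hence $D$ is invertible modulo $p$, and $p$ does not divide its norm.

For a general $\mathcal C$, take $\mathcal B=\mathcal Z(\mathcal C)$, so that $D=\operatorname{FPdim}(\mathcal C)^2$. Finally, $\operatorname{FPdim}(\operatorname{Rep}H)=\dim H$. ∎

## 7. Proof of Theorem D

Put $N=N(\mathcal B)$, $e=r!$ and $s=2r^2$. For each simple $V$, write the scalar $z_V$ as $\theta_V^{-2}$. By Lemma 2(b), $\theta_V^{2N}=1$. By Lemma 2(c), it suffices to bound the order of each $\theta_V$ in terms of $r$.

Fix $i$, and put $Z=P_i$ and $\theta=\theta_{X_i}$. The only eigenvalue of $z_Z$ is $\theta^{-2}$.

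**Step 1: choice of $X$.** Let $S\subset\mathrm{Gr}\otimes\mathbb Q$ be the subalgebra of semisimple elements, and let $x\mapsto x_{\mathrm{ss}}$ be the projection onto $S$ along the nilradical. By Theorem B, $S$ is a product of subfields of $\mathbb Q(\zeta_N)$, each of degree at most $r$. So each $n\in(\mathbb Z/2N)^\times$ acts on $S$ by a Galois automorphism $g_n$, and $e$-th powers act trivially.

The image of $R$ in $\mathrm{Gr}\otimes\mathbb C$ is a multiple of an idempotent, so it lies in $S\otimes\mathbb C$. All its coefficients are positive. Hence there is a simple $X$ such that $[X_i]$ has nonzero coefficient in $[X]_{\mathrm{ss}}$.

Let $m(n)\in\mathbb Q$ be the coefficient of $[X_i]$ in $g_n([X]_{\mathrm{ss}})$. Then $m(1)\neq0$, and $m(vn)=m(n)$ whenever $v$ is an $e$-th power. For almost all primes $\ell\equiv n\pmod{2N}$,
$$[X]^\ell\equiv[X]_{\mathrm{ss}}^\ell\equiv g_n([X]_{\mathrm{ss}})\pmod\ell.$$
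Therefore $h(\ell)\equiv m(n)\pmod\ell$ for these primes.

**Step 2: an exponential identity.** By (5) and Lemma 2(c), $z^{-1}_{V\otimes W}\xi^2_{V\otimes W}=z_V^{-1}\otimes z_W$. Since $T$ is a quotient of some $V\otimes W$, the eigenvalues of $\theta_X\xi_T$ on $\operatorname{Hom}(X,T)$ lie in
$$\Lambda=\{\pm\theta_V/\theta_W:V,W\text{ simple}\},\qquad|\Lambda|\le s.$$
By Proposition 5, $\theta_X^nt(n)=\sum_{\lambda\in\Lambda}f_\lambda(n)\lambda^n$ for some polynomials $f_\lambda$.

By (6) and Lemma 2(c), $\Phi_n^2=z_{A_n}^{-1}z_X^{\otimes n}$. Its only eigenvalue on $\operatorname{Hom}(Z,A_n)$ is $(\theta\theta_X^{-n})^2$. Let $n$ be coprime to $2N$, with inverse $\bar n$ modulo $2N$. Since $n-1$ is even, the only eigenvalue of $E_n^n$ is $w_n^n$, where $w_n=\theta^{1-\bar n}\theta_X^{1-n}$.

Thus $t(n)/w_n$ is a sum of $h(n)$ $n$-th roots of unity. It is also a polynomial on each invertible class modulo $2N$. By Lemma 6 and Step 1, the constant term of that polynomial is $m(n)$. With $b_\lambda=f_\lambda(0)/(\theta\theta_X)$, this says
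$$\sum_{\lambda\in\Lambda}b_\lambda\lambda^n=m(n)\theta^{-\bar n}\qquad\text{for }n\in(\mathbb Z/2N)^\times.\tag{10}$$

**Step 3: the bound.** Let $p^a>1$ be the exact power of a prime $p$ dividing the order of $\theta$, and let $p^A$ be the exact power dividing $2N$. Restrict (10) to $n\equiv1\pmod{2N/p^A}$. We obtain a function $G$ on $\mathbb Z/p^A$ that is a combination of at most $s$ additive characters $n\mapsto\lambda^n$ and satisfies
$$G(n)=m(n)\rho^{\bar n}\quad\text{for units }n,$$
where $\rho$ has order $p^a$. Call the $\lambda$ that occur the *frequencies* of $G$.

Let $U$ be the group of $e$-th powers in $(\mathbb Z/p^A)^\times$. For $v\in U$, choose a field automorphism $\alpha_v$ of $\mathbb C$ that raises $p^A$-th roots of unity to the power $v$. Put $G_v(n)=\alpha_v(G(vn))$. Then $G_v=G$ on units, and the frequencies of $G_v$ are the $v^2$-th powers of those of $G$.

*Bounding $p$.* Suppose $p>2es+1$. The function $G-G_v$ vanishes on units, so its Fourier coefficients are constant on cosets of the group of $p$-th roots of unity. At most $2s<p$ of them are nonzero, so $G=G_v$.

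The frequencies of $G$ are therefore stable under $\lambda\mapsto\lambda^{v^2}$ for all $v\in U$. The orbit of any $\lambda\neq1$ has at least $(p-1)/(2e)>s$ elements. Hence $G$ is constant. But some $v\in U$ is not $1$ modulo $p$, and then $G(v)=m(1)\rho^{\bar v}\neq G(1)$. This contradiction shows that $p\le2es+1$.

*Bounding $a$.* Let $c-2$ be the $p$-adic valuation of $e$, and suppose $a>c$. Every $n\equiv1\pmod{p^c}$ lies in $U$. So the function
$$j\longmapsto G(1+p^cj)=m(1)\rho^{(1+p^cj)^{-1}}$$
has minimal period $p^{a-c}$. It therefore has a frequency $\nu$ of order $p^{a-c}$.

The same function equals $G_v(1+p^cj)$ for every $v\in U$. Hence every $\nu^{\bar v^2}$ is the $p^c$-th power of a frequency of $G$. There are at least $\varphi(p^{a-c})/(4e)$ distinct elements $\nu^{\bar v^2}$, where $\varphi$ is Euler's function. Thus $\varphi(p^{a-c})\le4es$.

Both $p$ and $a$ are now bounded in terms of $r$, and so is the order of $\theta$. ∎

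## 8. Remaining questions

We have not proved the converse of Theorem C, that every prime dividing the quasi-exponent divides the norm of the dimension. It holds for semisimple Hopf algebras [EG1] and for pointed ones [EG2]. Theorems B–D use characteristic zero through Lemma 6, and we do not know whether Frobenius–Perron dimensions are always cyclotomic in positive characteristic.
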